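\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[letterpaper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
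\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fP}{\mathfrak P}\newcommand{\fG}{\mathfrak G}\newcommand{\fB}{\mathfrak B}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\loc}{\mathrm{loc}}\newcommand{\LG}{\mathrm{LG}}
\newcommand{\st}{\mathrm{st}}\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Cont}{Cont}

\begin{document}

\title[The $K$-theoretic LG/CY correspondence]{The $K$-theoretic Landau--Ginzburg/Calabi--Yau Correspondence in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oh and Sreedhar identified the virtual structure sheaf of the space of quasimaps to a hypersurface with a cosection localized class in the geometric phase of a gauged linear sigma model.

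We compare this class with its counterpart in the Landau--Ginzburg phase, in every genus and degree, for every smooth projective hypersurface which is Calabi--Yau or of general type. The comparison is a finite identity in the integral $K$-theory of $\Mb_{g,n}$, with correction terms built from indices on Picard stacks. It follows that the two phases determine each other, and that the Landau--Ginzburg generating series is a Laurent polynomial in every genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{KL}, Kiem and Li defined $K$-theoretic FJRW invariants by cosection localization, with a $K$-theoretic Landau--Ginzburg/Calabi--Yau (LG/CY) correspondence in view. In \cite{OS}, Oh and Sreedhar expressed cosection localization through Koszul $2$-periodic complexes. They showed that in the geometric phase of the gauged linear sigma model the localized class is the virtual structure sheaf of a quasimap space, up to a sign and a determinant. This places both theories in one model and leaves the problem of passing from one phase to the other. To our knowledge this passage has been studied in $K$-theory only in genus zero or over a fixed smooth curve. Here we carry it out over the moduli of stable curves of any genus.

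Let $F\in\C[x_1,\dots,x_N]$ be homogeneous of degree $r\ge2$ with an isolated critical point, and let $X\subset\PP^{N-1}$ be its zero locus. We assume $N\le r$; the Calabi--Yau case is $N=r$. Fix $g\ge 0$ and $n\ge1$ with $2g-2+n>0$. Both phases parametrize marked curves with a line bundle $L$ of degree $d\in\Z$. Let $P_i$ be the fibre of $L$ and $\LL_i$ the cotangent line at the $i$-th marking. An \emph{admissible insertion} is an element $f$ of the ideal $(P_1^{-1},\dots,P_n^{-1})$ of $\Z[P_i^{-1},\LL_i]$.

The geometric phase is the space $Q_{g,n}(X,d)$ of $(0+)$-stable quasimaps. The LG phase is the space $S_{g,n,d}$ of spin curves $L^r\cong\omega_C(-\Delta)$, where $\Delta$ is a divisor of light points which avoid the nodes (Section~\ref{sec:fields}). Put $M=L^{-r}\otimes\omega_C$, let $\pi$ be the universal curve and $\st$ the map to $\Mb_{g,n}$, and define
\begin{align*}
\Omega^X_{g,d}(f)&=\st_*\big(f\cdot[\cO^\vir_{Q_{g,n}(X,d)}]\big),\\
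\Omega^\LG_{g,d}(f)&=\st_*\big(f\cdot(-1)^{\chi(M)}\det(R\pi_*M)^{-1}\cdot[\cO^\vir_{S_{g,n,d},\loc}]\big).
\end{align*}
The sign and the determinant are those of \cite{OS}. Our main theorem is stated below; the graphs are defined in Section~\ref{sec:zeros} and their contributions in Section~\ref{sec:setup}.

\begin{mainthm}
For every $d\in\Z$ and every admissible $f$, we have in $K(\Mb_{g,n})$
\[
\Omega^\LG_{g,d}(f)=\Omega^X_{g,d}(f)+\sum_\Gamma\st_*\Big(\mathsf C_\Gamma(f)\cdot\prod_{v\ \mathrm{Higgs}}\big[\cO^\vir_{Q_{g_v,n_v}(X,d_v)}\big]\Big).
\]
The sum is over the graphs of type $(g,n,d)$ with at least one Coulomb vertex, and each push-forward is taken from the quotient by $\Aut\Gamma$. Only finitely many terms are nonzero, and all of them vanish for $d\ll0$.
\end{mainthm}

The class $\mathsf C_\Gamma(f)$ is the index of an explicit tautological complex on a Picard stack. It depends on $N$ and $r$ but not on $F$. The theorem has the following consequences.
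\begin{enumerate}
\item The series $\sum_dt^d\,\Omega^\LG_{g,d}(f)$ is a Laurent polynomial, although infinitely many of the spaces $S_{g,n,d}$ are nonempty. So no analytic continuation is needed to reach the geometric phase.
\item The narrow $K$-theoretic FJRW classes of $(F,\mu_r)$ are finite sums of quasimap classes of $X$. For $N=1$, Chiodo's $K$-theoretic Witten class \cite{Ch1} becomes a single index on a Picard stack (Corollary~\ref{cor:fjrw}).
\item The permutation-equivariant theories of the two phases determine each other. In genus $g$, the classes of $X$ in all degrees are determined by those of genus $h\le g$ and degree at most $(2h-2)/r$ (Corollary~\ref{cor:equiv}).
\end{enumerate}
By the wall-crossing formula of Zhang and Zhou \cite{ZZ}, the quasimap invariants of $X$ are its permutation-equivariant quantum $K$-invariants after an explicit shift of the input. Thus the theorem is also a statement about the quantum $K$-theory of $X$ in the sense of \cite{Lee}.

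The reason behind the theorem is the following. Consider the Koszul $2$-periodic complex on the stack of all fields, with no stability condition on the fields, and twist it by the determinant of \cite{OS}. With this twist every stratum which is unstable for the LG phase is acyclic, so the index on the whole stack is $\Omega^\LG$. Seen from the geometric phase, finitely many unstable strata survive, and these are the graphs. On the Jacobian of a smooth curve their twist is $r^2-N$ times the theta divisor. For the quintic $r^2-N=20$, which is the number of extra solutions of its $q$-difference equation found in \cite{Wen}.

We treat only ambient insertions on $X$, and we do not evaluate the indices $\mathsf C_\Gamma$ in closed form.

\subsection{Plan of the paper and earlier work}
Section~\ref{sec:K} extends the localized class of \cite{OS} so that it can be pushed forward from Artin stacks. Section~\ref{sec:pic} constructs the stratifications we use. Section~\ref{sec:LG} computes the index from the LG side and Section~\ref{sec:main} from the geometric side.

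In cohomology, the correspondence for the quintic is due to Chiodo and Ruan \cite{CR} in genus zero and to Guo and Ross \cite{GR} in genus one. All genera are treated in the recent preprints \cite{GJR,CCF}, by torus localization on logarithmic and mixed-spin-P moduli spaces. Our proof is independent of these. The bound $(2h-2)/r$ is familiar in cohomology from the effective invariants of \cite{CJR}.

In $K$-theory, genus zero has been studied in \cite{TY,Wen,AL,Caz}. Gu\'er\'e \cite{Gu} computed both sides for the quintic modulo $41$ in a range of genera, and raised the question of comparing them. For a fixed smooth curve, the Coulomb term is the contribution of the topological saddles of \cite{BFKX}.

Our method is non-abelian localization, as developed by Teleman and Woodward \cite{TW} and Halpern-Leistner \cite{HL}. Its use on Gieseker bundles over $\Mb_{g,n}$ comes from Frenkel, Teleman and Tolland \cite{FTT}; see also \cite{HLH}. Lemma~\ref{lem:finite} is a variant of the finiteness theorem of \cite{FTT}.

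\section{Localized Indices}\label{sec:K}

\subsection{Conventions and Notation}
We work over $\C$. Stacks are algebraic, possibly derived, and locally of finite type with affine stabilizers. Functors are derived, and DM means Deligne--Mumford. We write $G_0$ for the Grothendieck group of coherent sheaves, and $K=G_0$ on a smooth stack. If $\cX$ is quasi-smooth, $[\cO_\cX]\in G_0(\cX)$ is its virtual structure sheaf \cite{CFK}. For a perfect complex $E$ we put $\Det E=\det E[-\rk E]$. If $E$ has amplitude $[0,1]$, we put $\Tot E=\Spec\Sym E^\vee$.

Push-forward from a stack of finite type has finite cohomological dimension, commutes with filtered colimits, and satisfies base change and the projection formula \cite{DG}. Push-forward from a general stack is the limit of the push-forwards from its open substacks of finite type.

\subsection{The Class $\theta$}
Let $\Lambda=\C[\epsilon]$ with $\epsilon$ in degree $-1$. Let $\cG$ be a bounded quasi-coherent complex of $\cO_B\otimes\Lambda$-modules on a stack $B$. The triangle $\cG\to\cG\otimes_\Lambda\C\to\cG\otimes_\Lambda\C[2]$ shows that the cohomology sheaves of $\cG\otimes_\Lambda\C$ are $2$-periodic in very negative degrees. Denote the even and odd ones by $\widehat H^\pm(\cG)$.

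\begin{defn}
If $\widehat H^\pm(\cG)$ are coherent, we put $\theta(\cG)=[\widehat H^+(\cG)]-[\widehat H^-(\cG)]$.
\end{defn}

This follows the localized intersection product of Kato and Saito \cite{KS}. A triangle gives a six-term exact sequence, so $\theta$ is additive.

A \emph{potential} on a derived stack $\cY$ is a class $w\in H^{-1}(\cY,\cO_\cY)$, that is, a map $\cY\to\Spec\Lambda$. It makes all complexes on $\cY$, and their push-forwards, into $\Lambda$-modules. Suppose that $\cY$ is locally the derived zero locus of a section $\beta$ of a vector bundle on a scheme. Then $w$ is locally a cosection $\alpha$ with $\langle\alpha,\beta\rangle=0$, and $\widehat H^\pm(\cO_\cY)$ is the cohomology of the Koszul $2$-periodic complex $\{\alpha,\beta\}$. It is supported on the \emph{degeneracy locus} $Z=Z(\alpha,\beta)$. We write $\theta(\cY)=\theta(\cO_\cY)\in G_0(Z)$.

\begin{lem}\label{lem:theta}
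Let $\cY$ be as above, DM and of finite type.
\begin{enumerate}[label=(\roman*)]
\item Let $h:\cY\to B$ be a map to a DM stack which is proper on $Z$, and let $\cG$ be perfect. Then $\theta(h_*\cG)=h_*([\cG]\cdot\theta(\cY))$.
\item If $\cY$ maps to $\A^1$ and $Z=Z_0\times\A^1$, then $\theta(\cY_t)\in G_0(Z_0)$ is independent of $t$.
\end{enumerate}
\end{lem}
\begin{proof}
The spectral sequence $R^ih_*(\cG\otimes H^j(\cO_\cY\otimes_\Lambda\C))\Rightarrow H^{i+j}(h_*\cG\otimes_\Lambda\C)$ has finitely many nonzero columns. For $j\ll0$ it is $2$-periodic with coherent terms. The alternating sum over one period is the same on every page, which gives (i). For (ii), the six-term sequence shows that $\theta(\cY_t)$ is the Gysin restriction of $\theta(\cY)$ to $t$. This is independent of $t$ by homotopy invariance of $G_0$.
\end{proof}

\subsection{Two Comparisons}
\begin{lem}\label{lem:KL}
Let $\cY$ be the derived zero locus of a section $\beta$ of a vector bundle $V$ on a smooth separated DM stack $U$. Then $\theta(\cY)$ is the Kiem--Li class $[\cO^\vir_{\cY,\loc}]$ for the cosection induced by $w$.
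\end{lem}
\begin{proof}
Represent $w$ by a \v Cech cocycle $\sum_k\alpha_k$ with $\alpha_k\in\check C^k(\bigwedge^{k+1}V^\vee)$. On the deformation of $U$ to the normal cone of $Z(\beta)$, the sum $\sum_kt^k\alpha_k$ is a cocycle for the Koszul complex of $\beta/t$. At $t=0$ we obtain the Koszul $2$-periodic complex on the cone formed by $\alpha_0|_{Z(\beta)}$ and the tautological section. By \cite[Theorem 3.5 and Corollary 3.6]{OS}, its even minus odd cohomology is the Kiem--Li class. Now apply Lemma~\ref{lem:theta}(ii).
\end{proof}

The next lemma is the comparison \cite[Theorem 4.6]{OS}, in a form which also covers finite quotients of products of quasimap spaces. The first deformation in the proof is that of Chang and Li \cite{CL}.

\begin{lem}\label{lem:pfield}
Let $\cQ$ be a quasi-smooth DM stack of finite type and $E=[E_0\to E_1]$ a complex of vector bundles. Let $s$ be a section of $E$ whose derived zero locus $\cX$ is quasi-smooth. Give $\cY=\Spec\Sym(E[1])$ the potential $s$. Then the degeneracy locus is $\cX$, and
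$\Det(E[1])\cdot\theta(\cY)=[\cO_\cX]$.
\end{lem}
\begin{proof}
A point of $\cY$ is a pair $(\xi,p)$ with $p\in H^1(E_\xi)^\vee$. It is degenerate if and only if $s(\xi)=0$ and $p$ kills the image of $ds:H^1(T_{\cQ,\xi})\to H^1(E_\xi)$. This map is onto because $\cX$ is quasi-smooth. The first claim follows.

Let $z$ be the tautological section on $\Tot E$. The derived zero locus of $s-tz$ in $\Tot E\times\A^1$, with the section $z$, deforms $(\cQ,s)$ to $(\Tot(E|_\cX),z)$. Next scale the differential of $E$ to zero. In both families every fibre is quasi-smooth and $z$ has zero locus $\cX$. By Lemma~\ref{lem:theta}(ii) we may therefore assume
\[
\cO_\cY=\cO_\cX\otimes\Sym(E_0^\vee\oplus E_1)\otimes\textstyle\bigwedge^\bullet(E_0\oplus E_1^\vee),
\]
with $w$ the identity tensor. Multiplication by $w$ is the Koszul differential of a regular sequence. Its cohomology is $\cO_\cX\otimes\det E$, in parity $\rk E$.
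\end{proof}

\subsection{Contracting Strata}
A \emph{central cocharacter} of a stack $\cZ$ is a homomorphism from $\Gm$ to the automorphisms of the identity of $\cZ$. We allow rational multiples of cocharacters. A central cocharacter splits every complex into weight spaces, and push-forward to a DM stack kills the nonzero weights. The weights of a perfect complex can be read on its geometric fibres.

\begin{defn}\label{def:contr}
A closed substack $\cS$ of a stack of finite type is \emph{contracting}, with centre $\cZ$ and normal complex $\cN$, if the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\cN$ is perfect on $\cS$, and the local cohomology $R\Gamma_\cS\cO$ has an exhaustive well-ordered filtration with associated graded $\Det\cN\otimes\Sym^\bullet\cN$.
\item $\cS=\Tot\sigma$ for a vector bundle $\sigma$ on $\cZ$, and some central cocharacter of $\cZ$ has negative weights on $\sigma$ and positive weights on $\cN|_\cZ$.
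\end{enumerate}
\end{defn}

For a regular immersion, (a) holds with the normal bundle and the filtration by pole order.

\begin{lem}\label{lem:contr}
Let $\cS$ be contracting and $\cG$ perfect. The push-forward of $R\Gamma_\cS\cG$ to a DM stack is a successive extension of the push-forwards of finitely many terms of
\[
\big(\cG\otimes\Det\cN\otimes\Sym^\bullet(\cN\oplus\sigma^\vee)\big)|_\cZ ,
\]
and the other terms push forward to zero. It vanishes if some central cocharacter of $\cZ$ has nonnegative weights on $\cN\oplus\sigma^\vee$ and positive weights on $\cG\otimes\Det\cN$.
\end{lem}
\begin{proof}
Let $q:\cS\to\cZ$ be the projection, $I$ the ideal of the zero section, and $\cF$ a perfect complex on $\cS$. The complexes $q_*(I^k\otimes\cF)$ filter $q_*\cF$ with quotients $\Sym^k\sigma^\vee\otimes\cF|_\cZ$. Their weights for the cocharacter in (b) tend to $+\infty$ with $k$. Apply this to the graded pieces in (a), tensored with $\cG$. Only finitely many of the resulting terms have a part of weight zero. Under the last hypothesis, every term has positive weights for the given cocharacter.
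\end{proof}

\section{Picard Stacks}\label{sec:pic}

\subsection{Curves and Line Bundles}
All curves $(C,y_1,\dots,y_n)$ are nodal with $\omega_{\log}$ nef. The \emph{special points} are the nodes and the markings. A \emph{bubble} is a smooth rational component with two special points. Let $\fP=\fP_{g,n}$ be the smooth stack of pairs $(C,H)$, where $H$ is a line bundle of a fixed total degree which has positive degree on every bubble. Let $\fP^{\le c}$ be the open substack on which the negative degrees of $H$ on components add up to at least $-c$. These substacks are of finite type and exhaust $\fP$. We use the same superscript for their preimages in other stacks. The universal curve over $\fP^{\le c}$ is projective, so the complexes $R\pi_*$ below have global resolutions there.

An \emph{$r$-curve} $\cC$ is a balanced twisted curve with stabilizer $\mu_r$ at every special point and no other stacky points. We write $C$ for its coarse curve, and $\LL_i$ always refers to $C$. Consider pairs $(\cC,L)$ with $\deg L=d$, such that $\mu_r$ acts trivially on $L$ at the markings. The bundles $L^r$ and $M=L^{-r}\otimes\omega_C$ descend to $C$. We define
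\[
\fP^+=\{(\cC,L):(C,L^r)\in\fP\},\qquad \fP^-=\{(\cC,L):(C,M)\in\fP\}.
\]
Thus $H=L^r$ on $\fP^+$ and $H=M$ on $\fP^-$. The maps $\rho:\fP^\pm\to\fP$ extract an $r$-th root of the smoothing parameter of each node, and then an $r$-th root of a line bundle. The second step is \'etale, and $\rho$ is proper, flat and quasi-finite \cite{Ol,Ch2}. So $\rho_*$ preserves perfect complexes.

The \emph{line} of a node is the product of the tangent lines to its two branches. A cocharacter of $\Aut(C,H)$ is described by the weights $v$ of $H$ at the special points, which are constant on every component that is not a bubble. We use three facts.
\begin{enumerate}[label=(W\arabic*)]
\item On a bubble with $\deg H=m$ and end weights $v,v'$, the tangent line at the first end has weight $(v-v')/m$.
\item The weights of the cohomology of an equivariant line bundle on $\cC$ lie in the convex hull of its weights at the special points. This follows from the normalization sequence and the case of $\PP^1$.
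\item Let $\nu$ be the sum of the node lines of $C$ of positive weight. For $\cG$ perfect on $\fP^\pm$,
\[
\min\wt(\det\nu\otimes\rho_*\cG)\ \ge\ \tfrac1r\wt\det\nu+\min\wt\cG .
\]
Indeed, the structure sheaf of a fibre of $\rho$ is filtered by the monomials in the roots of the smoothing parameters with exponents less than $r$.
\end{enumerate}

\subsection{Long Chains}
The degree of a bubble, or of a chain of bubbles, means the degree of $H$. A maximal chain is \emph{long} if it contains a marking or has degree at least $2$. The \emph{Gieseker loci} $\fG\subset\fP$ and $\fG^\pm\subset\fP^\pm$ are the open substacks with no long chains. The nodes joining a long chain to the rest of the curve are its \emph{end nodes}. Its other special points are \emph{inner}. Let $\gamma_\ch$ be the cocharacter with $v=-1$ at the inner points and $v=0$ at all other special points.

\begin{lem}\label{lem:chain}
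Let $\cG$ be a direct sum of perfect complexes on $\fP^\pm$. Suppose that $\gamma_\ch$ has nonnegative weights on $\cG$ at every point whose bubbles all have degree one. Then $\st_*\cG\to\st_*(\cG|_{\fG^\pm})$ is an isomorphism. The same holds for the open substack of $\fP^\pm$ on which no bubble is marked.
\end{lem}
\begin{proof}
The total degree $\ell$ of the long chains is upper semicontinuous on $\fP$, and it drops exactly when an end node is smoothed. So each level set $\cS_\ell$ is smooth, and its normal bundle $\nu$ is the sum of the lines of the end nodes.

The stack of two-pointed chains of degree $m$ is $[\A^{m-1}/\Gm^{m+1}]$, the versal deformation of the chain of $m$ bubbles of degree one. Indeed, the map from this quotient is \'etale, the points of both stacks are the compositions of $m$, and a composition with $k$ parts has automorphism group $\Gm^{k+1}$ in both. Hence $\cS_\ell=\Tot\sigma$ over the locus where all bubbles have degree one, with $\sigma$ the sum of the lines of the inner nodes.

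Number the special points of a long chain $0,\dots,m$, starting at an end node. Put $v_j=-j(m-j)$ if the chain is unmarked and $v_j=-j(2m-j)$ if it is marked, and put $v=0$ elsewhere. This function is strictly convex on each long chain. By (W1), $\nu$ has positive weights and $\sigma$ has negative weights. So $\cS_\ell^{\le c}$ is contracting for every $c$.

The cocharacter $\gamma_\ch$ has positive weights on $\nu$ and nonpositive weights on $\sigma$. For $\ell>0$ it has positive weights on $\det\nu\otimes\rho_*\cG$, by (W3). By Lemma~\ref{lem:contr} these strata do not contribute. Now take the limit over $c$.
\end{proof}

\subsection{Finiteness}
Let $\fP'$ be a finite product of stacks $\fP_{g_u,n_u}$, and let $\Mb'=\prod\Mb_{g_u,n_u}$. We allow $(g_u,n_u)=(0,2)$. In that case $\Mb_{0,2}$ is a point, and $\fP_{0,2}$ is the stack of chains, or $B\Gm$ in degree zero.

\begin{defn}
A \emph{step cocharacter} $\gamma$ is one which rotates only bubbles of degree one, and at most two in each maximal chain. Put $\|\gamma\|=\max|v|$ and $\langle\gamma\rangle=\sum v\cdot\deg H$, summed over the components which are not rotated. A perfect complex on $\fP'$ is \emph{positive} if there are $\kappa>0$ and $A$ such that, at every point and for every step cocharacter, its weights are at least $-\kappa\langle\gamma\rangle-A\|\gamma\|$.
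\end{defn}

\begin{lem}\label{lem:finite}
Let $\cG$ be positive. Its push-forward to $\Mb'$ is perfect, and equals the push-forward from each member of a cofinal family of open substacks of finite type.
\end{lem}
\begin{proof}
A factor of type $(0,2)$ is a single stratum, contracted by a strictly convex cocharacter. Stratify the other factors by $\ell$ as above. Delete the long chains and mark their end nodes. What remains is a Gieseker bundle, or equivalently a torsion-free sheaf of rank one on a stable curve \cite{EP}. Refine the stratification by the Harder--Narasimhan type of this sheaf with respect to $\omega_{\log}$.

Let $\mu_1>\dots>\mu_k$ be the slopes and $C_1,\dots,C_k$ the supports of the graded pieces. The associated graded sheaf corresponds to the curve with a bubble of degree one at each point of $C_i\cap C_j$, $i<j$. Extensions between the graded pieces are local at these points. They smooth the node between the bubble and $C_i$, while the node between the bubble and $C_j$ is normal to the stratum. So each stratum is the total space of a sum $\sigma$ of node lines over a centre, and its normal bundle $\nu$ is also a sum of node lines.

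Define a step cocharacter $\gamma$ by $v=-\mu_i$ on $C_i$. At the inner points of a long chain, let $v$ be the least of its values at the end nodes. By (W1), $\gamma$ has nonnegative weights on $\nu\oplus\sigma^\vee$. They become positive once we add the strictly convex cocharacter of Lemma~\ref{lem:chain}. So the strata are contracting. Each centre is a torus gerbe over a stack of semistable sheaves, and has a relative good moduli space which is proper over $\Mb'$ \cite{Si,Al}. By Lemma~\ref{lem:contr}, each stratum contributes a perfect complex.

The number of maximal chains is bounded, so $-\langle\gamma_\ch\rangle\ge\ell-O(1)$. By positivity and Lemma~\ref{lem:contr}, strata with large $\ell$ do not contribute. For bounded $\ell$, Riemann--Roch gives
\[
-\langle\gamma\rangle=\sum_i\mu_i^2\deg\omega_{\log}|_{C_i}+O(\|\gamma\|)\ \ge\ \|\gamma\|^2-O(\|\gamma\|).
\]
So strata with large slopes do not contribute either, and finitely many strata remain.

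Every stratum has a neighbourhood of finite type. Passing to a more generic stratum lowers $\ell$, or keeps $\ell$ and lowers the Harder--Narasimhan polygon. Hence the open finite unions of strata are cofinal. Take those which contain all the contributing strata.
\end{proof}

\subsection{Zeros of a Section}\label{sec:zeros}
In this subsection $r\ge1$ and $N\ge1$ are arbitrary. We stratify the stack $\cW=\Tot(R\pi_*L^{\oplus N})$ over $\fP^+$, whose points are triples $(\cC,L,x)$. Orders of vanishing are measured on the coarse curve, so they lie in $\frac1r\Z$.

\begin{defn}\label{def:graph}
A \emph{graph} of type $(g,n,d)$ is a connected graph $\Gamma$ with $n$ labelled legs and two kinds of vertices, \emph{Higgs} and \emph{Coulomb}. Every edge $e$ joins vertices of different kinds and has a degree $\delta_e\in\frac1r\Z_{>0}$. Every vertex $v$ has a genus $g_v$, a valence $n_v$ with $2g_v-2+n_v\ge0$, and a degree $d_v\in\frac1r\Z$. We require $d_v\in\Z_{\ge0}$ at Higgs vertices and $d_v\ge0$ at vertices of type $(0,2)$. The total genus is $g$, and $\sum d_v+\sum\delta_e=d$.
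\end{defn}

Let $\cZ_\Gamma$ be the stack of triples $(\cC,L,x)$ glued according to $\Gamma$ from the following unlabelled pieces.
\begin{itemize}
\item A Higgs vertex carries a $(0+)$-stable quasimap to $\PP^{N-1}$. That is, $x$ is nonzero at its special points and $L$ is positive on its bubbles.
\item A Coulomb vertex $u$ carries a curve $\cC_u$ with a line bundle $L_u$, positive on bubbles, and $x=0$.
\item A vertex of type $(0,2)$ and degree zero, of either kind, is a single special point.
\item An edge is a bubble with $\deg L=\delta_e$, on which $x$ vanishes to order $\delta_e$ at the Coulomb end.
\end{itemize}
The derived structure of $\cZ_\Gamma$ comes from the quasimap spaces. Let $\nu$ and $\sigma$ be the sums of the lines of the nodes of $\cC$ which are Coulomb ends and Higgs ends of edges, respectively. Let $\gamma_u$ be the cocharacter which scales $L_u$ with weight one, fixes the other vertices, and rotates the edges at $u$. It is central once the vertices are labelled, and $\sum_u\gamma_u$ is central on $\cZ_\Gamma$.

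Now take any geometric point of $\cW$. Let $\cC_0$ be the union of the components on which $x\equiv0$ and the special points at which $x=0$. Let $\cC_1$ be the union of the other components, normalized at the points of $\cC_0$. Let $z_e\in\cC_1$ be the points over $\cC_0$, and let $\delta_e$ be the order of $x$ at $z_e$. Then $x$ is a section of $L_1^{\oplus N}$, where
\[
L_1=L|_{\cC_1}\big(-\textstyle\sum\delta_ez_e\big),
\]
and as such it is nonzero at all special points of $\cC_1$. We obtain a graph. Its Coulomb vertices are the connected components of $(\cC_0,L)$, its Higgs vertices are those of $(\cC_1,L_1)$, and its edges are the $z_e$. For $j\ge1$, let $D_j\subset\cC$ be the closed substack with ideal $\cO_{\cC_1}(-j\sum\delta_ez_e)$. Thus
\begin{equation}\label{eq:D}
0\to L_1^j\to L^j\to L^j|_{D_j}\to0 .
\end{equation}

\begin{lem}\label{lem:zeros}
The loci $\cS_\Gamma$ with a given graph stratify $\cW$. Finitely many of them meet $\cW^{\le c}$. They can be ordered so that the initial unions are open and $\cS^{\le c}_\Gamma$ is contracting in its initial union. The centre is $\cZ_\Gamma^{\le c}$, the bundle is $\sigma$, the cocharacter is $\sum_u\gamma_u$, and the normal complex is $\nu\oplus R\pi_*(L|_{D_1})^{\oplus N}$.
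\end{lem}
\begin{proof}
Let $\fB_\Gamma$ parametrize points of $\fP^+$ together with a decomposition $(\cC_0,\cC_1,\delta_e)$ of type $\Gamma$. It is smooth, and $\fB_\Gamma\to\fP^+$ is finite and unramified with normal bundle $\nu$. Put $\overline\cS_\Gamma=\Tot(R\pi_*L_1^{\oplus N})$ over $\fB_\Gamma$. Let $\cS_\Gamma\subset\overline\cS_\Gamma$ be the open substack on which the section is nonzero at the special points of $\cC_1$.

The map $\overline\cS_\Gamma\to\cW$ is finite and unramified. Order graphs lexicographically by
\[
\big(\deg\omega_{\log}|_{\cC_0},\ \deg L|_{\cC_0},\ \textstyle\sum\delta_e\big).
\]
A point of $\overline\cS_\Gamma\setminus\cS_\Gamma$ maps to a point with a strictly larger graph. Indeed, either $x$ vanishes on a further component which is not a bubble, or it vanishes on further bubbles only, or else $\sum\delta_e$ grows. So the initial unions are open. In its initial union, $\cS_\Gamma$ is finite and unramified. It is a monomorphism because $x$ determines the decomposition. Hence it is a closed immersion.

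We check Definition~\ref{def:contr}(a). An unramified map is a closed immersion followed by an \'etale map \cite{Ry}, and local cohomology is unchanged on an \'etale neighbourhood. So we may first filter by pole order along $\fB_\Gamma$, which gives $\Det\nu\otimes\Sym^\bullet\nu$. Next write $T_1=R\pi_*(L|_{D_1})^{\oplus N}=[V_0\to V_1]$. By \eqref{eq:D}, $\overline\cS_\Gamma$ is the pull-back to $\cW\times_{\fP^+}\fB_\Gamma$ of the zero section of $\Tot T_1$. The local cohomology of that zero section is
\[
\Det V_0\otimes\Sym^\bullet V_0\otimes\Sym^\bullet(V_1^\vee[1])=\Det T_1\otimes\Sym^\bullet T_1 .
\]
Functions on $\Tot T_1$ which vanish on the zero section lower the symmetric degree. So this degree gives the required filtration.

We check (b). On $\cS_\Gamma$ the bundle $L_1$ has nonnegative degree on every component, and a bubble on which it has degree zero must contain some $z_e$. Contracting these bubbles gives stable quasimaps, or points, and does not change $R\pi_*L_1^j$. Conversely, $\cC_1$ is recovered by inserting at most one bubble at each $z_e$. The stack of such insertions at one marking is $[\A^1/\Gm]$. Its universal family is the blow-up of the marking over the origin, and its coordinate smooths the new node. For a point vertex between two edges, the one or two bubbles are parametrized in the same way by the node between them. For a point vertex with a leg there is exactly one bubble. The gerbe $z_e$ and the restriction of $L$ to it are pulled back from the origin, and hence so is the gluing to $\cC_0$. Therefore $\cS_\Gamma=\Tot\sigma$ over $\cZ_\Gamma$.

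The bound $c$ involves only $\cC_0$, so it is a condition on the centre. By (W1), $\nu$ has positive weights and $\sigma$ has negative weights. Finally $T_1$ is an extension of $R\pi_*(L|_{\cC_0})^{\oplus N}$, of weight one, by the jets at the $z_e$. These have weights $j/\delta_e$ for integers $0<j<\delta_e$.
\end{proof}

\begin{remk}\label{rem:variant}
The same proof stratifies the open substack of $\cW$ on which no bubble is marked, if isolated markings are left out of $\cC_0$. The open stratum is then the locus where $x$ is nonzero at all nodes and generic points, and both ends of every edge are nodes.
\end{remk}

\section{The Landau--Ginzburg Phase}\label{sec:LG}

\subsection{Stacks of Fields}\label{sec:fields}
We return to the polynomial $F$, with $r\ge2$ and $N\le r$. Put
\[
\cY^\pm=\Tot\big(R\pi_*L^{\oplus N}\oplus R\pi_*M\big)\longrightarrow\fP^\pm,\qquad \cD=\Det(R\pi_*M)^{-1}.
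\]
The points of $\cY^\pm$ are quadruples $(\cC,L,x,p)$. The image of $pF(x)$ under the trace $R\pi_*\omega_C\to\cO[-1]$ is a potential $w$. By Serre duality, $(R\pi_*M)^\vee=R\pi_*L^r[1]$.

Let $\cY^\circ\subset\cY^-$ be the open substack with no marked bubbles. Let $\cY^\LG\subset\cY^\circ$ be the open substack on which $p$ is nonzero at all nodes and generic points. Then $\cY^\LG=\Tot(R\pi_*L^{\oplus N})$ over the stack $S_{g,n,d}$ of such triples $(\cC,L,p)$.

With $\Delta=\operatorname{div}p$ we have $L^r\cong\omega_C(-\Delta)$. The pair $(C,\Delta)$ is a weighted stable curve \cite{Ha}, in which the markings have weight slightly less than one and the unordered points of $\Delta$ have much smaller weight. So $S_{g,n,d}$ is a smooth proper DM stack. It is classical, since it has the expected dimension $3g-3+n+\deg\Delta$. The cosection induced by $w$ is that of \cite{CLL,KL}. It vanishes only where $p\,dF(x)=0$, that is, where $x=0$. By Lemma~\ref{lem:KL}, $\theta(\cY^\LG)$ is the localized class $[\cO^\vir_{S_{g,n,d},\loc}]$.

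Fix an admissible monomial $f=\prod P_i^{-k_i}\LL_i^{b_i}$, so that $k_i,b_i\ge0$ and $\sum k_i>0$. For $\cY$ open in $\cY^\pm$, let
\[
\mathbf I(\cY)=\st_*\big((\cD\otimes f)|_\cY\big),
\]
a complex of $\Lambda$-modules on $\Mb_{g,n}$. By Lemma~\ref{lem:theta}(i),
\begin{equation}\label{eq:LG}
\Omega^\LG_{g,d}(f)=\theta(\mathbf I(\cY^\LG)).
\end{equation}

\subsection{Changing the Sign of the Bubbles}
\begin{lem}\label{lem:flop}
There is an isomorphism $\cY^+|_{\fG^+}\cong\cY^-|_{\fG^-}$ over $\Mb_{g,n}$ which preserves $w$, $\cD$, $P_i$ and $\LL_i$.
\end{lem}
\begin{proof}
On $\fG^\pm$ every bubble is $[\PP^1/\mu_r]$, and $L$ pulls back to $\cO_{\PP^1}(\pm1)$. \'Etale locally on the stable model, the universal cover $\PP^1$ extends to a neighbourhood of the bubble. Contracting it there gives a representable contraction $\phi:\cC\to\cC^{\st}$ onto a stable $r$-curve.

We apply the correspondence of \cite{EP} on these covers. On $\fG^+$, the sheaf $\cF=\phi_*L$ is a flat family of torsion-free sheaves of rank one, and $(\cC,L)=(\PP(\cF),\cO(1))$. The families which occur are those that, near each node, are locally free or are pulled back from the ideal $(\xi,s)$ on $[\{\xi\eta=ss'\}/\mu_r]$, up to a character. The dual of $(\xi,s)$ is $(\xi,s')$ up to a character, and duality commutes with base change. So $(\cC,L)\mapsto(\PP(\cF^\vee),\cO(-1))$ is an isomorphism $\fG^+\to\fG^-$.

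Let $\psi^\pm:\cC^\pm\to C^{\st}$ be the maps from the two universal curves to the coarse stable curve. The total spaces $\cC^\pm$ are smooth. Together with $L$, they are identified away from the bubbles, which have codimension two. By Hartogs' theorem, the underived direct images of $L$, $M$ and $\omega_C$ under $\psi^+$ and $\psi^-$ agree, compatibly with the map $(x,p)\mapsto pF(x)$. On a coarse bubble, the direct images of these three bundles have degree at least $-1$. So their higher direct images under $\psi^\pm$ vanish. This identifies $R\pi_*L$, $R\pi_*M$ and $w$ on the two sides. The markings are away from the bubbles, so $P_i$ and $\LL_i$ are preserved.
\end{proof}

\begin{thm}\label{thm:LG}
There is an isomorphism $\mathbf I(\cY^\LG)\cong\mathbf I(\cY^+)$ of complexes of $\Lambda$-modules.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:flop}, it is enough to show that the three restriction maps in
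\[
\mathbf I(\cY^\LG)\leftarrow\mathbf I(\cY^\circ)\to\mathbf I(\cY^-|_{\fG^-})\cong\mathbf I(\cY^+|_{\fG^+})\leftarrow\mathbf I(\cY^+)
\]
are isomorphisms. They are $\Lambda$-linear, so we may forget $w$. The push-forward of $\cD\otimes f$ to $\fP^\pm$ is the direct sum of perfect complexes
\[
\cG=\cD\otimes f\otimes\Sym^\bullet(R\pi_*L^{\oplus N})^\vee\otimes\Sym^\bullet(R\pi_*M)^\vee .
\]
At a point whose bubbles have degree one, let $\iota$ be the number of inner points. The part of $R\Gamma(C,H)$ of nonzero $\gamma_\ch$-weight is a vector space $V$ of dimension $\iota$, in degree zero and of weight $-1$. It consists of the sections on the long chains which vanish at the end nodes.

\emph{The third map.} Here $H=L^r$. The factor $\cD\otimes\Sym^\bullet(R\pi_*M)^\vee$ has the weights of $\det V^{-1}\otimes\bigwedge^\bullet V$, which are nonnegative. By (W2), so are the weights of $(R\pi_*L)^\vee$. By (W1), so are those of $P_i^{-1}$ and $\LL_i$. Lemma~\ref{lem:chain} applies.

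\emph{The second map.} Here $H=M$ and the chains are unmarked. The line $\cD$ has weight $\iota$, the line $f$ has weight zero, and $(R\pi_*M)^\vee$ has nonnegative weights. On each bubble $L$ has degree $-1/r$. Its direct image on the coarse bubble therefore has degree $-1$ and no cohomology. By the normalization sequence, the part of $R\Gamma(\cC,L)$ of nonzero weight lies in degree one. It has one line of weight $1/r$ for each inner node at which $\mu_r$ acts trivially on $L$. Let $\iota_0\le\iota$ be the number of these nodes. Then $\cG$ has weights at least $\iota-N\iota_0/r$. This is nonnegative because $N\le r$, and Lemma~\ref{lem:chain} applies.

\emph{The first map.} Push forward to $\Tot(R\pi_*H)$ over $\fP$, with $H=M$. The result is the pull-back of
\[
\Det(R\pi_*H)^{-1}\otimes\rho_*\big(f\otimes\Sym^\bullet(R\pi_*L^{\oplus N})^\vee\big).
\]
Stratify by the zeros of $p$, using Remark~\ref{rem:variant} for one section of $H$ on untwisted curves. The preimage of the open stratum is $\cY^\LG$.

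Consider another stratum, with its cocharacter $\sum\gamma_u$. The bundle $H$ has weight one on the Coulomb vertices and zero on the Higgs vertices. By \eqref{eq:D}, the line $\Det(R\pi_*H)^{-1}\otimes\Det R\pi_*(H|_{D_1})$ comes from the Higgs vertices, so it has weight zero. The bundle $L$ has weight $-1/r$ or $0$ at each special point, so $(R\pi_*L)^\vee$ has nonnegative weights by (W2). By (W3), the weights to be tested in Lemma~\ref{lem:contr} are at least
\[
\frac1r\wt\det\nu+\frac1r\sum_{y_i\in\cC_0}k_i .
\]
If $\Gamma$ has an edge, the first term is positive. Otherwise $\cC_0=\cC$, and the second term is positive. So the stratum does not contribute. Now take the limit over $c$.
\end{proof}

The usual space of LG quasimaps with $\varepsilon=0$ \cite{RR}, with all markings in the sector of the unit, also keeps $\Delta$ away from the markings. It is the open substack $\cY^{\varepsilon=0}\subset\cY^-$ on which $p$ is nonzero at all special points. It gives the same classes for a range of insertions.

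\begin{lem}\label{lem:eps}
Let $r\ge3$, $r/2<k_i\le3r/2$ and $b_i=\lceil k_i/r\rceil$. Then $\mathbf I(\cY^{\varepsilon=0})\cong\mathbf I(\cY^\LG)$.
\end{lem}
\begin{proof}
We repeat the arguments for the second and first maps with $\cY^-$ in place of $\cY^\circ$. Only the marked bubbles are new. Drop the index $i$ and put $\tau=b-k/r$, so that $0\le\tau<k/r\le1+\tau$. Since $M|_y=P^{-r}\LL$, the insertion at $y$ has weight $\frac kr\wt M|_y+\tau\wt\LL$.

On a marked bubble of degree one, $L$ has degree $-2/r$ and no cohomology, and $\mu_r$ acts nontrivially on $L$ at its node. So a marked chain contributes at least $1-k/r+\tau$ to the $\gamma_\ch$-weight of $\cG$ if it has degree one, and at least $2-k/r$ otherwise. Both numbers are nonnegative. Hence $\mathbf I(\cY^-)\cong\mathbf I(\cY^-|_{\fG^-})$.

Now stratify by Lemma~\ref{lem:zeros}. A marking at the Coulomb end of an edge of degree $\delta\ge1$ contributes $k/r-\tau/\delta>0$, and $L$ has negative weight there. A marking at the Higgs end contributes $\tau/\delta\ge0$. There $L$ has weight $1/(r\delta)$. But $L$ has negative degree on this edge, and its $H^1$ has the negative weights $1/(r\delta)-j/\delta$ with $j\ge1$. So $(R\pi_*L)^\vee$ still has nonnegative weights. Every stratum other than the open one has $\nu\ne0$ or a marking in $\cC_0$, so it does not contribute. Hence $\mathbf I(\cY^-)\cong\mathbf I(\cY^{\varepsilon=0})$.
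\end{proof}

\section{The Correspondence}\label{sec:main}

\subsection{Setup}\label{sec:setup}
Let $\Gamma$ be a graph of type $(g,n,d)$. We write $v$ for its Higgs vertices and $u$ for its Coulomb vertices.

\medskip
\noindent\textbf{Moduli spaces.} Put
\[
Q_\Gamma=\prod_vQ_{g_v,n_v}(\PP^{N-1},d_v),\qquad Q_\Gamma^X=\prod_vQ_{g_v,n_v}(X,d_v),\qquad \Mb_\Gamma=\prod_u\Mb_{g_u,n_u},
\]
where $Q_{0,2}(Y,0)=Y$. Let $E_\Gamma=R\pi_*L_1^r$ on $Q_\Gamma$. A point vertex contributes $\cO(r)$ to it. Then $Q_\Gamma^X$ is the derived zero locus of the section $F(x)$ of $E_\Gamma$. It is quasi-smooth because $X$ is smooth, and it carries the usual obstruction theory \cite{CKM}. The map $\st$ on $\cZ_\Gamma$ factors through
\[
\cQ_\Gamma=[(Q_\Gamma\times\Mb_\Gamma)/\Aut\Gamma].
\]

\noindent\textbf{The Euler series.} On $\cZ_\Gamma$ put $T=R\pi_*(L|_{D_1})^{\oplus N}\oplus R\pi_*(L^r|_{D_r})[1]$. Let $P_e$ be the fibre of $L$, and $q_e$ the cotangent line of the coarse bubble, at the Higgs end of the edge $e$. In $K$-theory, with $j$ running over integers,
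\begin{equation}\label{eq:T}
T=\sum_uR\pi_*(N\,L_u-L_u^r)+\sum_e\Big(N\sum_{0<j<\delta_e}P_eq_e^j-\sum_{0<j<r\delta_e}P_e^rq_e^j\Big).
\end{equation}
The line $q_e$ has weight $1/\delta_e$ for $\sum\gamma_u$, so $T$ has positive weights. Define
\[
\mathsf E_\Gamma=\Det(\nu\oplus T)\otimes\Sym^\bullet(\nu\oplus T\oplus\sigma^\vee).
\]
This is the expansion of $1/\lambda_{-1}((\nu+T+\sigma)^\vee)$ in increasing weights. Only finitely many terms of $f\otimes\mathsf E_\Gamma$ have a part of weight zero.

\medskip
\noindent\textbf{Contributions.} The \emph{Coulomb class} $\mathsf C_\Gamma(f)$ is the push-forward of $f\otimes\mathsf E_\Gamma$ along $\cZ_\Gamma\to\cQ_\Gamma$. It is perfect by Lemma~\ref{lem:C} below. We put
\[
\Cont_\Gamma(f)=\st_*\big(\mathsf C_\Gamma(f)\cdot[\cO^\vir_{Q^X_\Gamma}]\big),
\]
where the push-forward is taken from $[(Q^X_\Gamma\times\Mb_\Gamma)/\Aut\Gamma]$. If $\Gamma$ is a single Higgs vertex, then $\Cont_\Gamma(f)=\Omega^X_{g,d}(f)$, because extracting roots of the smoothing parameters does not change the direct image of $\cO$.

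\subsection{Proof of the Correspondence}
\begin{lem}\label{lem:C}
The push-forward to $\cQ_\Gamma$ of each term of $f\otimes\mathsf E_\Gamma$ is perfect. On $Q_\Gamma\times\Mb_\Gamma$ it is attained on a cofinal family of open substacks of finite type. It is a Laurent polynomial in the lines $P,\LL$ at the markings of $Q_\Gamma$, with coefficients in perfect complexes on $\Mb_\Gamma$.
\end{lem}
\begin{proof}
We may label the vertices and edges. Consider the map $\cZ_\Gamma\to Q_\Gamma\times\prod_u\fP_{g_u,n_u}$ given by $H=L_u^r$. The coarse edge $e$ amounts to an $r\delta_e$-th root $q_e$ of $H|_{z_e}\otimes P_e^{-r}$. The remaining data are $r$-th roots, as for $\rho$. So this map is proper, flat and quasi-finite.

The roots at the nodes of the quasimaps do not affect push-forwards. Apart from them, the map and the given term are pulled back from the classifying stack of the lines $P,\LL$. So the push-forward is a direct sum of monomials in $P,\LL$ times perfect complexes $\cG$ on $\prod_u\fP_{g_u,n_u}$. The sum is finite. Indeed, the exponents are weights of cocharacters which fix the $L_u$ and move only finitely many lines in the given term.

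By Lemma~\ref{lem:finite} it remains to show that each $\cG$ is positive. Lift a step cocharacter $\gamma$ to $\cZ_\Gamma$ so that it fixes the Higgs vertices. It rotates a bounded number of bubbles, all of bounded degree. By (W1) and (W2), the roots of the smoothing parameters and all factors other than $\det R\pi_*(N\,L_u-L_u^r)$ have weights $O(\|\gamma\|)$. Apply Riemann--Roch to the connected subcurves between the rotated bubbles. On such a subcurve $L$ has $1/r$ times the weight and the degree of $H$. So the determinants have total weight
\[
-(1-N/r^2)\langle\gamma\rangle+O(\|\gamma\|).
\]
Since $N<r^2$, the complex $\cG$ is positive.
\end{proof}

\begin{lem}\label{lem:graphs}
Fix $g$, $n$ and $f$. For all but finitely many graphs of degree $d$, and for all graphs when $d\ll0$, some $\gamma_u$ has positive weights on $f\otimes\mathsf E_\Gamma$.
\end{lem}
\begin{proof}
The weights of $\gamma_u$ on $\nu$, $T$ and $\sigma^\vee$ are nonnegative. Its weight on $f$ is bounded, and so are $g_u$ and $n_u$. We have
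\[
\sum_{0<j<\delta}\frac j\delta\ge\frac{\delta-1}2,\qquad \sum_{0<j<r\delta}\frac j\delta\le\frac{r^2\delta}2 .
\]
Put $m_u=d_u+\frac12\sum_{e\ni u}\delta_e$. By \eqref{eq:T} and Riemann--Roch, the weights of $f\otimes\mathsf E_\Gamma$ are at least $-(r^2-N)(m_u+A)$, for a constant $A\ge0$ independent of $\Gamma$ and $d$.

Suppose that no $\gamma_u$ has positive weights. Then $m_u\ge-A$ for all $u$. Vertices of type $(0,2)$ have $m_u\ge0$, and there are at most $2g-2+n$ other vertices. Now
\[
d=\sum_vd_v+\sum_um_u+\frac12\sum_e\delta_e .
\]
This gives $d\ge-(2g-2+n)A$. For given $d$ it bounds the number of edges and all the degrees.
\end{proof}

\begin{thm}\label{thm:main}
Let $r\ge2$, $N\le r$, $n\ge1$ and $2g-2+n>0$. For every $d\in\Z$ and every admissible $f$, we have in $K(\Mb_{g,n})$
\[
\Omega^\LG_{g,d}(f)=\Omega^X_{g,d}(f)+\sum_\Gamma\Cont_\Gamma(f),
\]
where $\Gamma$ runs over the graphs of type $(g,n,d)$ with at least one Coulomb vertex. Only finitely many terms are nonzero, and all of them vanish for $d\ll0$.
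\end{thm}
\begin{proof}
We may assume that $f$ is a monomial. By \eqref{eq:LG} and Theorem~\ref{thm:LG}, the left side is $\theta(\mathbf I(\cY^+))$. The push-forward of $\cD\otimes f$ from $\cY^+$ to $\cW$ is
\[
f\otimes\Det(R\pi_*L^r[1])\otimes\Sym^\bullet(R\pi_*L^r[1]),
\]
and $\epsilon$ acts on it as multiplication by $F(x)$. Restrict to $\cW^{\le c}$ and filter by local cohomology along the strata of Lemma~\ref{lem:zeros}. The graded pieces for $\Gamma$ are the restriction of this complex to $\cS_\Gamma^{\le c}$, tensored with the terms of $\Det\cN\otimes\Sym^\bullet\cN$. Here $\cN=\nu\oplus R\pi_*(L|_{D_1})^{\oplus N}$.

On $\cS_\Gamma$ the section $F(x)$ lifts to $R\pi_*L_1^r$. This complex and its section are pulled back from $(E_\Gamma,F(x))$ on $\cQ_\Gamma$. By \eqref{eq:D}, the algebra $\Sym^\bullet(R\pi_*L^r[1])$ has an exhaustive filtration by $\Sym^\bullet(E_\Gamma[1])$-modules, with quotients
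\[
\Sym^\bullet(E_\Gamma[1])\otimes\Sym^k\big(R\pi_*(L^r|_{D_r})[1]\big).
\]
This filtration is $\Lambda$-linear. The determinant factors in the same way. Put
\[
\mathcal K_\Gamma=\Det(E_\Gamma[1])\otimes\Sym^\bullet(E_\Gamma[1]),
\]
a $\Lambda$-module on $\cQ_\Gamma$. The graded pieces are now the pull-back of $\mathcal K_\Gamma$ tensored with the terms of $f\otimes\Det(\nu\oplus T)\otimes\Sym^\bullet(\nu\oplus T)$, and $\Lambda$ acts only through $\mathcal K_\Gamma$.

Push forward to $\cQ_\Gamma$, using the projection formula and the filtration by powers of $I$ from the proof of Lemma~\ref{lem:contr}. The contribution of $\Gamma$ becomes a successive extension of the complexes $\mathcal K_\Gamma\otimes\cG_c$. Here $\cG_c$ runs over the push-forwards from $\cZ_\Gamma^{\le c}$ of the terms of $f\otimes\mathsf E_\Gamma$.

These filtrations are compatible with increasing $c$. By Lemma~\ref{lem:graphs}, all nonzero pieces come from a finite set of graphs and terms which is independent of $c$. So we may pass to the limit piece by piece. By Lemma~\ref{lem:C}, each system $(\cG_c)$ is pro-isomorphic to a perfect complex $\cG$. Hence $\mathbf I(\cY^+)$ is a finite successive extension of the complexes $\st_*(\mathcal K_\Gamma\otimes\cG)$, and for each $\Gamma$ the classes $[\cG]$ add up to $\mathsf C_\Gamma(f)$. By Lemma~\ref{lem:theta}(i), and Lemma~\ref{lem:pfield} applied to $\cQ_\Gamma$,
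\[
\theta\big(\st_*(\mathcal K_\Gamma\otimes\cG)\big)=\st_*\big([\cG]\cdot[\cO^\vir_{Q^X_\Gamma}]\big).
\]
The formula follows from the additivity of $\theta$. The last sentence is Lemma~\ref{lem:graphs}.
\end{proof}

\subsection{Applications}
\begin{cor}
For admissible $f$, the series $\sum_dt^d\,\Omega^\LG_{g,d}(f)$ lies in $K(\Mb_{g,n})[t^{\pm1}]$.
\end{cor}
\begin{proof}
The space $S_{g,n,d}$ is empty for $rd>2g-2$, and the right side of Theorem~\ref{thm:main} vanishes for $d\ll0$.
\end{proof}

Let $0\le a_i\le r-2$ and $rd=2g-2-\sum a_i$. Let $S^a$ be the stack of $r$-th roots of $\omega_C(-\sum a_iy_i)$ on stable $r$-curves, and let $[\cO^\vir_{S^a,\loc}]$ be the $K$-theoretic FJRW class of \cite{KL}. Let $\mathbb E$ be the Hodge bundle.

\begin{cor}\label{cor:fjrw}
Let $k_i\ge0$, not all zero, and let $f=\prod_iP_i^{-k_i}\prod_{j=1}^{a_i}(1-P_i^{-r}\LL_i^j)$. Then
\[
\st_*\Big(\prod_iP_i^{-k_i}\cdot[\cO^\vir_{S^a,\loc}]\Big)=(-1)^{g-1}\det\mathbb E\cdot\sum_\Gamma\Cont_\Gamma(f),
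\]
summed over all graphs of type $(g,n,d)$. If $N=1$, only the single Coulomb vertex contributes.
\end{cor}
\begin{proof}
The jets of $p$ at the markings form a section of the bundle $J=\pi_*(M|_{\sum a_iy_i})$ on $S_{g,n,d}$. Its zero locus is $S^a$, of codimension $\rk J$. We have $[J]=\sum_i\sum_{j=1}^{a_i}P_i^{-r}\LL_i^j$, and $\lambda_{-1}(J)=\Det J\cdot[\cO_{S^a}]$ by the Koszul resolution. On $S^a$,
\[
\cD\otimes\Det J=\Det(R\pi_*\cO)^{-1}=(-1)^{g-1}(\det\mathbb E)^{-1}.
\]
Now apply Lemma~\ref{lem:theta}(i) to $\cY^\LG$ and to its restriction to $S^a$, and use Theorem~\ref{thm:main}. If $N=1$, then $X$ is empty.
\end{proof}

All our constructions are equivariant for permutations of the markings. Let $G$ be a subgroup of the symmetric group. A representation of $(\Gm^2)^n\rtimes G$ defines a $G$-equivariant insertion through the lines $P_i,\LL_i$. It gives \emph{permutation-equivariant} classes $\Omega^X$ and $\Omega^\LG$ in $K([\Mb_{g,n}/G])$. If its weights are admissible monomials, the proof of Theorem~\ref{thm:main} applies to the quotients by $G$, with graphs taken up to $G$.

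\begin{cor}\label{cor:equiv}
The permutation-equivariant classes $\Omega^X$ and $\Omega^\LG$ of genus at most $g$ determine each other, through formulas which do not depend on $F$. The classes $\Omega^X_{g,d}$ of all degrees are determined by the classes $\Omega^X_{h,d'}$ with $h\le g$ and $rd'\le2h-2$. For $r\ge3$ they are also determined by the corresponding classes of $\cY^{\varepsilon=0}$.
\end{cor}
\begin{proof}
Let $\ell$ be a line bundle on a separated DM stack of finite type. A power $\ell^m$ descends to the coarse space, so $1-\ell^m$ lowers the dimension of supports and is nilpotent on $G_0$. Apply this to $\prod P_i^{-1}$ and $\prod\LL_i$, on the quotients by $G$ of $S_{g,n,d}$ and $Q_{g,n}(\PP^{N-1},d)$. It follows that every insertion may be replaced by an integral combination of admissible ones.

By Lemma~\ref{lem:C}, $\Cont_\Gamma$ is obtained from the equivariant classes $\Omega^X$ of the Higgs vertices by external products, equivariant tensor powers, multiplication by classes independent of $F$, and push-forward. At a Higgs vertex of type $(0,2)$ the virtual structure sheaf pushes forward to $\lambda_{-1}((\pi_*L^r)^\vee)$, which is also independent of $F$. So $\Omega^X$ determines $\Omega^\LG$.

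Conversely, let $\Gamma$ have a Coulomb vertex, and let $v$ be a Higgs vertex. Then $g_v\le g$ and $2g_v-2+n_v\le2g-2+n$. If equality holds in the second relation, all other vertices have type $(0,2)$, and then $d_v<d$. So Theorem~\ref{thm:main} determines $\Omega^X$ from $\Omega^\LG$, by lexicographic induction on $(2g-2+n,d)$. For $rd>2g-2$ the LG term is zero, which gives the second claim.

For the third claim, apply Beilinson's resolution of the diagonal of $(\PP^{N-1})^n$, which is equivariant. Since $N\le r$, it lets us assume $r/2<k_i\le3r/2$ in every insertion on $X$. On $S_{g,n,d}$ the lines $\LL_i$ are pulled back from $\Mb_{g,n}$, so the exponents $b_i$ may be changed freely there. Now use Lemma~\ref{lem:eps}.
\end{proof}

\begin{exm}
We check the ranks in Theorem~\ref{thm:main} for the quintic, with $g=n=1$, $d=0$ and $f=P^{-k}$. Let $\eta=1$ if $5\mid k$, and $\eta=0$ otherwise.

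On the LG side, the $24$ nontrivial roots contribute $24\eta$. The trivial root contributes a $\mu_5$-isotypic part of the Milnor ring times $dx_1\cdots dx_5$, in odd degree. This part has dimension $205-\eta$. So $\Omega^\LG$ has rank $25\eta-205$.

On the other side, $\Omega^X$ has rank $\int_Xc_3=-200$. Over a smooth curve, a weight count as in Lemma~\ref{lem:graphs} leaves only the single Coulomb vertex, without bubbles. By Riemann--Roch on the Jacobian, its rank is the constant term at $P=0$ of
\[
P^{-k}\Big(\frac5{P-1}-\frac{25}{P^5-1}\Big),
\]
which is $25\eta-5$. The two sides agree.
\end{exm}

\begin{thebibliography}{BFKX}
\bibitem[AL]{AL} K. Aleshkin and C.-C. M. Liu, \emph{Wall-crossing for K-theoretic quasimap invariants I}, arXiv:2210.10315.
\bibitem[Al]{Al} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).
\bibitem[BFKX]{BFKX} M. Bullimore, A. Ferrari, H. Kim and G. Xu, \emph{The twisted index and topological saddles}, arXiv:2007.11603.
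\bibitem[Caz]{Caz} M. Cazaux, \emph{Permutation-equivariant quantum K-theory of Fermat singularities}, preprint.
\bibitem[CCF]{CCF} H.-L. Chang, Q. Chao and H. Fan, \emph{The all-genus LG/CY correspondence for Fermat hypersurfaces and diagonal quotients}, arXiv:2612.35375.
\bibitem[CL]{CL} H.-L. Chang and J. Li, \emph{Gromov--Witten invariants of stable maps with fields}, IMRN (2012).
\bibitem[CLL]{CLL} H.-L. Chang, J. Li and W.-P. Li, \emph{Witten's top Chern class via cosection localization}, Invent. Math. 200 (2015).
\bibitem[CJR]{CJR} Q. Chen, F. Janda and Y. Ruan, \emph{Punctured logarithmic R-maps}, preprint (2022).
\bibitem[Ch1]{Ch1} A. Chiodo, \emph{The Witten top Chern class via K-theory}, J. Algebraic Geom. 15 (2006).
\bibitem[Ch2]{Ch2} A. Chiodo, \emph{Stable twisted curves and their $r$-spin structures}, Ann. Inst. Fourier 58 (2008).
\bibitem[CR]{CR} A. Chiodo and Y. Ruan, \emph{Landau--Ginzburg/Calabi--Yau correspondence for quintic three-folds via symplectic transformations}, Invent. Math. 182 (2010).
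\bibitem[CFK]{CFK} I. Ciocan-Fontanine and M. Kapranov, \emph{Virtual fundamental classes via dg-manifolds}, Geom. Topol. 13 (2009).
\bibitem[CKM]{CKM} I. Ciocan-Fontanine, B. Kim and D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
\bibitem[DG]{DG} V. Drinfeld and D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).
\bibitem[EP]{EP} E. Esteves and M. Pacini, \emph{Semistable modifications of families of curves and compactified Jacobians}, Ark. Mat. 54 (2016).
\bibitem[FTT]{FTT} E. Frenkel, C. Teleman and A. J. Tolland, \emph{Gromov--Witten gauge theory}, Adv. Math. 288 (2016).
\bibitem[Gu]{Gu} J. Gu\'er\'e, \emph{Congruences on K-theoretic Gromov--Witten invariants}, Geom. Topol. 27 (2023).
\bibitem[GJR]{GJR} S. Guo, F. Janda and Y. Ruan, \emph{All genus Landau--Ginzburg/Calabi--Yau correspondence for quintic 3-folds}, arXiv:2612.38690.
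\bibitem[GR]{GR} S. Guo and D. Ross, \emph{The genus-one global mirror theorem for the quintic 3-fold}, Compos. Math. 155 (2019).
\bibitem[HL]{HL} D. Halpern-Leistner, \emph{Remarks on Theta-stratifications and derived categories}, arXiv:1502.03083.
\bibitem[HLH]{HLH} D. Halpern-Leistner and A. Fernandez Herrero, \emph{Quantum operations on the ring of symmetric functions}, preprint.
\bibitem[Ha]{Ha} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. 173 (2003).
\bibitem[KS]{KS} K. Kato and T. Saito, \emph{On the conductor formula of Bloch}, Publ. Math. IH\'ES 100 (2004).
\bibitem[KL]{KL} Y.-H. Kiem and J. Li, \emph{Localizing virtual structure sheaves by cosections}, arXiv:1705.09458.
\bibitem[Lee]{Lee} Y.-P. Lee, \emph{Quantum K-theory I: Foundations}, Duke Math. J. 121 (2004).
\bibitem[OS]{OS} J. Oh and B. Sreedhar, \emph{Localization by $2$-periodic complexes and virtual structure sheaves}, arXiv preprint (2019).
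\bibitem[Ol]{Ol} M. Olsson, \emph{(Log) twisted curves}, Compos. Math. 143 (2007).
\bibitem[RR]{RR} D. Ross and Y. Ruan, \emph{Wall-crossing in genus zero Landau--Ginzburg theory}, J. Reine Angew. Math. 733 (2017).
\bibitem[Ry]{Ry} D. Rydh, \emph{The canonical embedding of an unramified morphism in an \'etale morphism}, Math. Z. 268 (2011).
\bibitem[Si]{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).
\bibitem[TW]{TW} C. Teleman and C. Woodward, \emph{The index formula for the moduli of $G$-bundles on a curve}, Ann. of Math. 170 (2009).
\bibitem[TY]{TY} H.-H. Tseng and F. You, \emph{Wall-crossing in genus zero K-theoretic Landau--Ginzburg theory}, arXiv:1609.08176.
\bibitem[Wen]{Wen} Y. Wen, \emph{Difference equation for quintic 3-fold}, arXiv:2011.07527.
\bibitem[ZZ]{ZZ} M. Zhang and Y. Zhou, \emph{K-theoretic quasimap wall-crossing}, arXiv:2012.01401.
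\end{thebibliography}

\end{document}
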